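# Interlacing diffusions and the surface tension of non-intersecting geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a macroscopic number of non-intersecting directed paths that maximise their total weight in a Brownian environment. A diffusion on softly interlacing arrays, with an explicit invariant measure, gives the exact free energy of $k$ non-intersecting polymers on a ring of any size. At zero temperature this identifies the surface tension of the paths, at every density and slope, and yields an explicit variational principle for arbitrary boundary conditions. We solve it for the geodesic watermelon. A discrete form of the construction proves Sjöstrand's conjecture that random points in a diamond have a triangular Robinson–Schensted shape.

## 1 Introduction

Let $B_m$, $m\in\mathbb Z$, be independent standard Brownian motions. A directed path is a non-decreasing integer-valued function $\pi$ of time, and its weight is $\int dB_{\pi(t)}(t)$. The maximal weights of a single path form a system of Brownian motions with one-sided collisions. This is the particle system at the edge of the Gelfand–Tsetlin pattern valued diffusions of Warren [23] and of Assiotis, O'Connell and Warren [1].

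The other particles of the pattern correspond to several paths. The maximal weight of $K$ disjoint paths crossing $N$ lines has the law of the sum of the $K$ largest particles on level $N$, that is, of the $K$ largest eigenvalues of a Hermitian Brownian motion [17]. However, this identity requires the paths to start and end packed in opposite corners, and it does not say where they go.

When $K$ is comparable to $N$, the paths are the level lines of a surface, the ground state of a two-dimensional elastic medium with quenched disorder. One then asks for its surface tension and its limit shapes, which Cohn, Kenyon and Propp [8] found for tilings without disorder. We answer both questions.

Our main result, Theorem 3.1, states that paths which occupy a fraction $\theta$ of the lines, and make $j$ steps per line per unit time, collect at best the weight

$$\tau(\theta,j)=2\sqrt{j\,\theta(1-\theta)} \tag{1}$$

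per unit area. For arbitrary boundary conditions, the optimal family concentrates on the maximisers of $\iint\tau$.

Formula (1) comes from an exact solution on a ring. We show that the partition functions of $k$ non-intersecting O'Connell–Yor polymers [19] on $L$ cyclically arranged lines define a diffusion on rectangular Gelfand–Tsetlin patterns with soft interlacing. Its invariant measure is explicit, and gives the free energy at all temperatures (Theorem 2.1). At zero temperature, with a cost $\epsilon$ for each step, the optimal weight grows at the rate

$$\frac{k(L-k)}{\epsilon L}.$$

The numerator is the dimension of the space of patterns (Theorem 2.4).

We give two applications.

- **The geodesic watermelon** (Theorem 4.1). Put $F(\alpha)=(\alpha-\sin\alpha\cos\alpha)/\pi$. The optimal family of $F(\psi)N$ paths crossing an $N\times N$ box has, at time $F(\alpha)N$ and line $F(\beta)N$, the limiting density
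$$\frac{\cos(\alpha-\beta)-\cos\psi}{2\sin\alpha\sin\beta},$$
truncated to $[0,1]$.
- **Random permutations** (Theorem 4.3). The Young diagram of $n$ uniform points in $\{|x|+|y|\le1\}$, scaled by $\sqrt n$, converges to a triangle.

We now discuss earlier work. Sjöstrand [22] proved a variational principle for unions of monotone subsequences of random points. Its integrand was not identified. He conjectured the triangular shape, which determines it. Section 3 follows the general scheme of [8] and [22]; what is new there is the value of the integrand.

Basu, Ganguly, Hammond and Hegde [3] found the weight and width exponents of geodesic watermelons in solvable lattice models. Johnston and O'Connell [12] gave a formal variational description of the free energy of many non-intersecting polymers with packed endpoints, in which the surface is the Gelfand–Tsetlin pattern rather than the one formed by the paths. Non-intersecting polymers were studied by replica methods in [9], and stationary versions on the line were constructed in [2]. For one polymer on a ring see [5], and for other interlacing dynamics on a circle see [16].

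The density of our invariant measure is given by the superpotential of the Grassmannian, in the form due to Marsh and Rietsch [15]. Superpotentials entered the theory of polymers through [18] and [7], the latter using the geometric crystals of [4]. Our ring formula has a discrete counterpart in the theory of box–ball systems: their conserved energies are related to paths on a cylinder in [14], and their means are computed in [13]. The rectangular tableau in Section 4.2 is the box–ball carrier.

We treat the Brownian environment only, not the general diffusions of [1]. The variational principle is proved at zero temperature, and fluctuations are not studied.

The paper is organised as follows.

(i) Section 2 constructs the diffusion and computes the free energy on a ring.

(ii) Section 3 proves the variational principle.

(iii) Section 4 contains the applications.

(iv) The Appendix proves two elementary lemmas used throughout.

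## 2 Non-intersecting paths on a ring

### 2.1 Set up

A *height function* on a rectangle $\{m_0,\dots,m_1\}\times[t_0,t_1]$ is an integer-valued function $H(m,t)$, non-decreasing in $t$, such that

$$\eta_m(t):=H(m-1,t)-H(m,t)\in\{0,1\}.$$

It encodes a family of disjoint directed paths. Line $m$ is occupied when $\eta_m=1$, and $H(m,\cdot)$ increases when a path steps from line $m$ to line $m+1$. Simultaneous steps are allowed. The weight and the number of steps are

$$\mathcal W(H)=\sum_{m_0<m\le m_1}\int_{t_0}^{t_1}\eta_m\,dB_m,\qquad J(H)=\sum_{m_0<m\le m_1}\big(H(m,t_1)-H(m,t_0)\big).$$

Each integral is a finite sum of Brownian increments, so it is defined pathwise. Height functions are closed under maxima, minima and addition of integers.

Fix $1\le k<L$. A system of $k$ paths on the ring $\mathbb Z/L\mathbb Z$ is a height function on $\{0,\dots,L\}\times[0,t]$ with $H(L,\cdot)=H(0,\cdot)-k$. For $k$-subsets of the ring, write $I\to I'$ if $I'$ is obtained from $I$ by moving one element $m$ to a vacant site $m+1$. Given $\epsilon\in\mathbb R$, put $a=e^{-\epsilon}$ and $\ell=L\epsilon$, and define

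$$Z_t(I,I')=\sum_{n\ge0}a^n\sum_{I=I_0\to\cdots\to I_n=I'}\ \int_{0<t_1<\cdots<t_n<t}e^{\mathcal W}\,dt_1\cdots dt_n .$$

Here $\mathcal W$ is the weight of the system that makes these steps at these times.

For an array $x=(x_{rs})$, with $1\le r\le k$ and $1\le s\le L-k$, let

$$V_\ell(x)=e^{-x_{11}}+\sum e^{x_{rs}-x_{r+1,s}}+\sum e^{x_{rs}-x_{r,s+1}}+e^{x_{k,L-k}-\ell},\qquad \Psi(\ell)=\int e^{-V_\ell(x)}dx .$$

The sums run over all pairs of neighbouring entries. Thus $e^{-V_\ell}$ softly requires consecutive diagonals of the array to interlace inside $[0,\ell]$.

**Theorem 2.1.** *We have*

$$\lim_{t\to\infty}\frac1t\,\mathbb E\log\sum_{I,I'}Z_t(I,I')=\Gamma(\epsilon):=\frac{\Psi'(\ell)}{\Psi(\ell)} .$$

*Moreover, $\mathbb E\log Z_t(I,I)\le\Gamma(\epsilon)t$ for all $t$ and $I$.*

### 2.2 A diffusion on interlacing arrays

Consider vectors $v_1,\dots,v_L\in\mathbb R^k$ whose minors $p_I=\det(v_{i_1},\dots,v_{i_k})$, $i_1<\dots<i_k$, are all positive. The set of such tuples, modulo linear maps of positive determinant, is the positive Grassmannian $\mathsf G$. Extend the sequence by $v_{m+L}=(-1)^{k-1}v_m$, and define the $L$-periodic quantities

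$$\Delta_m=\det(v_m,\dots,v_{m+k-1}),\qquad U_m=\frac{\det(v_{m-1},v_{m+1},\dots,v_{m+k-1})}{\Delta_m}.$$

Put $U=\sum_{m=1}^LU_m$. The measure $\prod_{m=1}^L dv_m/\Delta_m$ is invariant under these linear maps, so it induces a measure $\omega$ on $\mathsf G$.

We use the following known coordinates; see [15] and [20]. Number the vectors in reverse order. Let $p_{rs}$ be the minor on

$$\{1,\dots,k-r\}\cup\{k-r+s+1,\dots,k+s\},$$

and put $x_{rs}=\log(p_{r-1,s-1}/p_{rs})+(r+s-1)\epsilon$.

**Proposition 2.2** ([15, 20]). *The map $x$ is a diffeomorphism from $\mathsf G$ onto $\mathbb R^{k(L-k)}$. It takes $\omega$ to a constant multiple of Lebesgue measure, and $aU=V_\ell(x)$. Every ratio $p_I/p_{I'}$ is a ratio of polynomials in the $e^{x_{rs}}$ with positive coefficients.*

In particular, $e^{-aU}\omega$ is a finite measure, and every $\log(p_I/p_{I'})$ is integrable under it.

Now let the vectors evolve by the Stratonovich equations

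$$dv_m=v_m\circ dB_m+a\,v_{m-1}\,dt,\qquad 1\le m\le L. \tag{2}$$

By multilinearity, and our choice of sign for $v_0$,

$$dp_{I'}=p_{I'}\circ\sum_{m\in I'}dB_m+a\sum_{I\to I'}p_I\,dt .$$

Hence

$$p_{I'}(t)=\sum_Ip_I(0)\,Z_t(I,I'). \tag{3}$$

The minors stay positive, so (2) defines a non-explosive diffusion on $\mathsf G$.

**Proposition 2.3.** *The normalisation of $e^{-aU}\omega$ is an invariant law for this diffusion.*

*Proof.* The generator is $\mathcal G=\frac12\sum_{m=1}^L D_m^2+a\xi$. Here the vector field $D_m$ scales $v_m$, and $\xi$ is the vector field $\dot v_m=v_{m-1}$. Each vector occurs in $k$ of the $\Delta_m$, and $\xi\Delta_m=U_m\Delta_m$. The divergences with respect to $\omega$ are therefore

$$\operatorname{div}D_m=0,\qquad \operatorname{div}\xi=-U .$$

Counting degrees gives $D_mU=U_{m+1}-U_m$ and $D_m^2U=U_{m+1}+U_m$.

Next, $\xi U_m=A_m+A_m'-U_m^2$, where

$$A_m=\frac{\det(v_{m-2},v_{m+1},\dots,v_{m+k-1})}{\Delta_m},\qquad A_m'=\frac{\det(v_{m-1},v_m,v_{m+2},\dots,v_{m+k-1})}{\Delta_m},$$

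and $A_m'=0$ if $k=1$. We claim that $A_m'+A_{m+1}=U_mU_{m+1}$.

For $k=1$ this is immediate. For $k\ge2$, write $[b,c]=\det(v_b,v_c,v_{m+2},\dots,v_{m+k-1})$. The claim then reads

$$\frac{[m-1,m]}{[m,m+1]}+\frac{[m-1,m+k]}{[m+1,m+k]}=\frac{[m-1,m+1]\,[m,m+k]}{[m,m+1]\,[m+1,m+k]},$$

which is the three-term Plücker relation.

Summing over $m$ gives $\xi U=-Q/2$, where $Q=\sum_m(U_{m+1}-U_m)^2$. The adjoint of $\mathcal G$ with respect to $\omega$ thus satisfies

$$e^{aU}\,\mathcal G^*e^{-aU}=\Big(\frac{a^2}2Q-aU\Big)+a^2\xi U+aU=0 .$$

The coefficients are smooth and the process does not explode. Invariance follows from Echeverría's theorem [10, Theorem 4.9.17]. ∎

*Proof of Theorem 2.1.* Start from the invariant law, with $\Delta_1(0)=1$. We have

$$d\log\Delta_m=\sum_{i=m}^{m+k-1}dB_i+aU_m\,dt,$$

with indices taken modulo $L$. Ratios of minors are stationary and have integrable logarithms. So all the $\mathbb E\log p_I(t)$ increase at one common constant rate. Averaging over $m$, this rate is

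$$\frac aL\,\mathbb E U=\frac1L\,\partial_\epsilon\log\int e^{-aU}\omega=\frac{\Psi'(\ell)}{\Psi(\ell)} .$$

By (3), $Z_t(I,I)\le p_I(t)/p_I(0)$, which gives the second assertion. Also by (3), $\sum Z_t(I,I')$ lies between $\sum_Ip_I(t)/\max_Ip_I(0)$ and $\sum_Ip_I(t)/\min_Ip_I(0)$. This gives the first. ∎

### 2.3 Zero temperature

For $\epsilon>0$, let $M_t(\epsilon)$ be the supremum of $\mathcal W-\epsilon J$ over all systems of $k$ paths on the ring during $[0,t]$, with free endpoints.

**Theorem 2.4.** *We have*

$$\lim_{t\to\infty}\frac{\mathbb EM_t(\epsilon)}t=\inf_{t>0}\frac{\mathbb EM_t(\epsilon)}t=\frac{k(L-k)}{\epsilon L}.$$

*Proof.* The mean is finite by Lemma A.1, and it is subadditive in $t$. So the limit exists and equals the infimum. By Brownian scaling it has the form $\gamma/\epsilon$.

Put $d=k(L-k)$. Substituting $x=\ell x'$ and using dominated convergence shows that $\Psi(\ell)/\ell^d$ tends, as $\ell\to\infty$, to the volume of the interlacing arrays in $[0,1]$. This volume is positive. By Prékopa's theorem $\log\Psi$ is concave, so $\ell\,\Psi'(\ell)/\Psi(\ell)\to d$. That is,

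$$\epsilon\,\Gamma(\epsilon)\longrightarrow d/L\qquad(\epsilon\to\infty).$$

At most $k$ steps are available from any state. Hence, for $0<\delta<1$,

$$\sum_{I,I'}Z_t(I,I')\le\binom Lk\exp\Big(kte^{-\delta\epsilon}+M_t\big((1-\delta)\epsilon\big)\Big).$$

Thus $\Gamma(\epsilon)\le ke^{-\delta\epsilon}+\gamma/((1-\delta)\epsilon)$. Letting $\epsilon\to\infty$ and then $\delta\to0$ gives $d/L\le\gamma$.

For the converse, fix $t$ and $I$. By scaling, $\epsilon^{-1}\log Z_{\epsilon^2t}(I,I)$ has the law of

$$\epsilon^{-1}\log\sum_{n\ge0}\epsilon^{2n}\sum_{I\to\cdots\to I}\int_{0<t_1<\dots<t_n<t}e^{\epsilon(\mathcal W-n)}\,dt_1\cdots dt_n .$$

This is bounded below by the weight of the system that never moves. Since $\mathcal W$ is continuous in the step times, its lower limit as $\epsilon\to\infty$ is at least the supremum of $\mathcal W-J$ over systems from $I$ to $I$.

That supremum is at least $M_t(1)-C_L$, because any two states can be joined instantly by a bounded number of steps. Fatou's lemma and the second assertion of Theorem 2.1 now give

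$$\mathbb EM_t(1)-C_L\le td/L .$$

Hence $\gamma\le d/L$. ∎

## 3 The variational principle

### 3.1 Statement

Let $\mathcal H$ be the set of functions $h(y,t)$ on $[0,1]^2$ that are non-decreasing in $t$ and satisfy

$$0\le h(y,t)-h(y',t)\le y'-y\qquad(y\le y').$$

Such a function is monotone in each variable, so it is differentiable almost everywhere [6]. Put

$$\theta_h=-\partial_yh,\qquad j_h=\partial_th,\qquad \mathcal I(h)=\iint\tau(\theta_h,j_h)\,dy\,dt,$$

with $\tau$ as in (1).

A height function $H$ on $R_N=\{0,\dots,N\}\times[0,N]$ has the rescaling $h^H(y,t)=N^{-1}H(Ny,Nt)$, interpolated linearly in $y$. It belongs to $\mathcal H$. Other aspect ratios reduce to this one by Brownian scaling.

**Theorem 3.1.** *Let $H_N$ be deterministic height functions on $R_N$, whose rescalings converge uniformly on the boundary of the unit square to a function $g$. Let $\mathcal H(g)$ be the set of $h\in\mathcal H$ that equal $g$ on the boundary, and let*

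$$G_N=\max\{\mathcal W(H):H=H_N\text{ on the boundary of }R_N\}.$$

*Then $\mathcal I$ attains its maximum on $\mathcal H(g)$, and*

$$N^{-2}G_N\longrightarrow\max_{\mathcal H(g)}\mathcal I$$

*almost surely and in mean. Given an $L^1$-neighbourhood of the set of maximisers, there is $c>0$ such that, for large $N$, it contains the rescalings of all optimal $H$ with probability at least $1-e^{-cN^2}$.*

We use three facts repeatedly.

**(C)** For each $H$ on $R_N$, the weight is Gaussian with variance at most $N^2$. By Gaussian concentration, the supremum of $\mathcal W$, or of $\mathcal W-\epsilon J$, over a deterministic class deviates from its mean by more than $u$ with probability at most $2e^{-u^2/2N^2}$. So, for a fixed finite union of classes, the mean supremum exceeds the largest of the separate means by only $O(N)$.

**(H)** By Helly's theorem, a uniformly bounded sequence in $\mathcal H$ has a subsequence converging pointwise, and hence in $L^1$.

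**(Z)** If $H$ is chosen independently of the Brownian increments in some region, then the weight it collects there has mean zero.

The suprema below can be restricted to countable families, so near-maximisers can be chosen measurably. We call them maximisers, since their error can be made arbitrarily small.

### 3.2 The surface tension

For $(\theta,j)\in[0,1]\times[0,\infty)$, put $P(m,t)=jt-\theta m$. Let $G_n(\theta,j,\delta)$ be the supremum of $\mathcal W(H)$ over height functions on $R_n$ with $\operatorname{osc}(H-P)\le\delta n$. Define

$$\tau_*(\theta,j)=\lim_{\delta\downarrow0}\limsup_{n\to\infty}n^{-2}\,\mathbb E\,G_n(\theta,j,\delta).$$

By (Z), $\tau_*\ge0$. Changing $\theta$ and $j$ by at most $\delta$ changes the oscillation by at most $2\delta n$, so $\tau_*$ is upper semicontinuous.

**Lemma 3.2.** $\tau_*\le\tau$.

*Proof.* Let $H$ be a maximiser for $G_n(\theta,j,\delta)$. Put $k=\lceil(\theta+\delta)n\rceil$ and $L=n+\lceil2\delta n\rceil+2$. Then $1\le k<L$ and

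$$0\le H(n,t)-H(0,t)+k\le L-n .$$

We can therefore extend $H$ to a system of $k$ paths on the ring of size $L$, by

$$H(m,t)=\max\{H(n,t)-(m-n),\ H(0,t)-k\},\qquad n\le m\le L .$$

The extension has $\operatorname{osc}(H-P)=O(\delta n)$. By (Z), its mean weight is still $\mathbb EG_n$.

Do this independently in consecutive time blocks of length $n$. Add integers to the resulting functions so that each block sits higher, relative to $P$, than the previous one by a sufficiently large multiple of $\delta n$. Their concatenation is then non-decreasing in time, and it makes $(j+O(\delta))nL$ steps per block. Theorem 2.4 gives

$$\mathbb EG_n(\theta,j,\delta)\le n\,\frac{k(L-k)}{\epsilon L}+\epsilon\,(j+O(\delta))\,nL .$$

Hence $\tau_*\le\theta(1-\theta)/\epsilon+\epsilon j$. The infimum of the right side over $\epsilon>0$ is $\tau(\theta,j)$. ∎

**Lemma 3.3.** *Let $h\in\mathcal H$ and $A,\delta>0$. There is an $L^1$-neighbourhood $\mathcal N$ of $h$ such that*

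$$\limsup_{N\to\infty}N^{-2}\,\mathbb E\sup\{\mathcal W(H):|H|\le AN,\ h^H\in\mathcal N\}\le\iint\tau_*(\theta_h,j_h)+\delta .$$

*Proof.* By Lemma 3.2, $\tau_*(\theta_h,j_h)$ is integrable. Fix a small $\rho>0$. Almost every interior point $p$ is both a Lebesgue point of this function and a point of differentiability of $h$. For such $p$, choose $\delta_p>0$ with

$$\limsup_n n^{-2}\,\mathbb EG_n\big(\theta_h(p),j_h(p),\delta_p\big)\le\tau_*\big(\theta_h(p),j_h(p)\big)+\rho .$$

Every sufficiently small square $Q$ centred at $p$, of side $r$, has two properties.

- On the doubled square, $h$ is within $\delta_pr/8$ of its tangent plane at $p$.
- The average of $\tau_*(\theta_h,j_h)$ over $Q$ is within $\rho$ of its value at $p$.

By Vitali's theorem, finitely many disjoint squares of this kind cover all but area $\rho^2$.

Suppose $h^H$ is close enough to $h$ in $L^1$. By monotonicity, its value at a point of $Q$ lies between its averages over two small boxes with a corner at that point. So on each $Q$ it is within $\delta_pr/4$ of the tangent plane. The supremum of the weight in $NQ$ therefore has mean at most

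$$N^2\iint_Q\big(\tau_*(\theta_h,j_h)+2\rho\big)+o(N^2).$$

The remainder is a finite union of rectangles, of total area at most $\rho^2N^2+O(N)$. This includes the effect of rounding. The total number of steps is $O(AN^2)$. Lemma A.1, with $\epsilon=\rho$, bounds the mean supremum of the weight in the remainder by $C(1+A)\rho N^2+O(N)$. Now take $\rho$ small. ∎

**Proposition 3.4.** $\tau_*=\tau$.

*Proof.* Since $0\le\tau_*\le\tau$, we may assume $0<\theta<1$ and $j>0$. Put $\epsilon=\sqrt{\theta(1-\theta)/j}$. The tangent plane of $\tau$ at $(\theta,j)$ is

$$\Lambda(\theta',j')=\frac{\theta(1-\theta)+(1-2\theta)(\theta'-\theta)}\epsilon+\epsilon j',$$

and

$$\Lambda-\tau=\frac{(\theta'-\theta)^2}\epsilon+\Big(\sqrt{\epsilon j'}-\sqrt{\theta'(1-\theta')/\epsilon}\Big)^2 .$$

This vanishes only at $(\theta,j)$, and tends to infinity with $j'$. Suppose that $\tau_*(\theta,j)<\tau(\theta,j)$. By upper semicontinuity, there is then $c>0$ with $\tau_*\le\Lambda-c$ everywhere.

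Consider the ring with $L=N$ and $k=\lfloor\theta N\rfloor$ during $[0,N]$. Normalise $H(0,0)=0$. By Theorem 2.4,

$$\mathbb EM_N(\epsilon)\ge N^2\,\frac{\theta(1-\theta)}\epsilon-O(N). \tag{4}$$

If $\sup|H|>AN$, then $J(H)\ge(A-2)N^2$. By Lemma A.1, applied with $\epsilon/4$, the supremum of $\mathcal W-\epsilon J$ over such $H$ has negative mean when $A$ is a large constant.

By (H), the rescalings of all other $H$ lie within $o(1)$, in $L^1$, of the compact set

$$\{h\in\mathcal H:|h|\le A,\ h(0,\cdot)-h(1,\cdot)=\theta\}.$$

Each $h$ in this set has $\iint\theta_h=\theta$. If $h^H$ is close enough to $h$ and $N$ is large, then

$$N^{-2}J(H)\ge\iint j_h-\frac c{4\epsilon}.$$

To see this, bound the total increase of $h^H$ below by the difference of its averages over thin strips near $t=1$ and $t=0$.

Lemma 3.3 now bounds the mean supremum of $N^{-2}(\mathcal W-\epsilon J)$ near $h$, for large $N$, by

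$$\iint\big(\Lambda(\theta_h,j_h)-c-\epsilon j_h\big)+\frac c2=\frac{\theta(1-\theta)}\epsilon-\frac c2 .$$

A finite subcover and (C) give a contradiction with (4). ∎

### 3.3 Proof of Theorem 3.1

By (H), the set $\mathcal H(g)$ is non-empty and compact in $L^1$, and the rescalings of all admissible $H$ lie within $o(1)$ of it. Let $\mathcal I^*$ be the supremum of $\mathcal I$ on this set. Lemma 3.3, Proposition 3.4, a finite subcover and (C) give

$$\limsup N^{-2}\,\mathbb EG_N\le\mathcal I^* .$$

For the lower bound, fix $h\in\mathcal H(g)$ and a small $\rho>0$. Write $\bar H(m,t)=\lfloor Nh(m/N,t/N)\rfloor$, which is a height function. For a suitable integer $b=o(N)$, the function

$$H^0=\max\{\bar H-b,\ \min\{H_N,\ \bar H+b\}\}$$

has the required boundary values, and its rescaling tends uniformly to $h$.

Let $p$ be a point of differentiability of $h$ and a Lebesgue point of $\tau(\theta_h,j_h)$, at which $\tau>0$. Write $(\theta,j)=(\theta_h(p),j_h(p))$, and put

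$$c_p=\min\{\theta,1-\theta,j\},\qquad \delta_p=\rho c_p .$$

By Vitali's theorem, choose finitely many disjoint squares $Q$, centred at such points, with the following property: on $Q$, of side $r$, the function $h$ is within $\delta_pr$ of its tangent plane at $p$. We can also arrange that

$$\sum_Q|Q|\,\tau\big(\theta_h(p),j_h(p)\big)\ge\mathcal I(h)-\rho .$$

For each $Q$, Proposition 3.4 gives an integer $n>1/\delta_p$, independent of $N$, with

$$\mathbb EG_n(\theta,j,\delta_p)\ge(1-\rho)\,\tau(\theta,j)\,n^2 .$$

Place translates of $R_n$ in $NQ$ on a regular grid. Keep them at distance $\lceil4\rho n\rceil$ from one another, and at distance at least $4\rho rN$ from the boundary of $NQ$. For large $N$ they fill a fraction $1-O(\rho)$ of it.

In each tile, take a maximiser for the corresponding copy of $G_n(\theta,j,\delta_p)$. Add an integer to bring it within $\delta_pn+1$ of the scaled tangent plane. By Lemma A.2, these functions and the values of $H^0$ on the boundary of $NQ$ extend to a height function on $NQ$. Outside the squares we use $H^0$.

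The resulting function is admissible, and depends only on the Brownian increments inside the tiles. By (Z), its mean weight is at least

$$(1-O(\rho))\,(\mathcal I(h)-\rho)\,N^2 .$$

Hence $N^{-2}\,\mathbb EG_N\to\mathcal I^*$. Almost sure convergence and convergence in mean follow from (C).

Finally, let $\mathcal C\subset\mathcal H(g)$ be a compact set containing no maximiser. Apply Lemma 3.3 at each $h\in\mathcal C$, with $\delta<\mathcal I^*-\mathcal I(h)$, and take a finite subcover. The best weight in a neighbourhood of $\mathcal C$ then has mean at most $(\mathcal I^*-c)N^2$, for some $c>0$.

Taking $\mathcal C=\mathcal H(g)$ would contradict the lower bound, so maximisers exist. Taking $\mathcal C$ to be the complement of an open neighbourhood of the maximisers, and using (C), gives the last assertion. ∎

## 4 Applications and examples

### 4.1 The geodesic watermelon

Fix $0<\kappa<1$ and put $K=\lfloor\kappa N\rfloor$. Consider $K$ disjoint paths of maximal total weight, from lines $1,\dots,K$ at time $0$ to lines $N-K+1,\dots,N$ at time $N$. The limiting boundary values are

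$$g(0,t)=\kappa,\qquad g(1,t)=0,\qquad g(y,0)=(\kappa-y)_+,\qquad g(y,1)=\min\{\kappa,1-y\}.$$

The function $F(\alpha)=(\alpha-\sin\alpha\cos\alpha)/\pi$ maps $[0,\pi]$ increasingly onto $[0,1]$. Define angles by

$$t=F(\alpha),\qquad y=F(\beta),\qquad \kappa=F(\psi).$$

Abbreviate $s_\alpha=\sin\alpha$, $c_\alpha=\cos\alpha$, and so on. Put

$$u=\frac{c_\psi-c_\alpha c_\beta}{s_\alpha s_\beta},\qquad \theta_*=\min\Big\{1,\Big(\frac{1-u}2\Big)_+\Big\}.$$

**Theorem 4.1.** *Almost surely, the rescaled height function of the optimal family converges uniformly to*

$$h_*(y,t)=\int_y^1\theta_*(y',t)\,dy' .$$

*The limiting density equals $0$ where $|\alpha-\beta|\ge\psi$. It equals $1$ where $\alpha+\beta\le\psi$ or $\alpha+\beta\ge2\pi-\psi$. Everywhere else it lies strictly between $0$ and $1$.*

*Proof.* The description of the regions follows from the definition of $u$. We show that $h_*$ is the unique maximiser in Theorem 3.1. Put

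$$\epsilon=s_\alpha/s_\beta,\qquad j_*=\theta_*(1-\theta_*)/\epsilon^2 .$$

*Admissibility.* Where $|u|<1$ we have $j_*=D/(4s_\alpha^4)$, with

$$D=s_\alpha^2s_\beta^2-(c_\psi-c_\alpha c_\beta)^2=s_\alpha^2s_\psi^2-(c_\beta-c_\alpha c_\psi)^2 .$$

In this region,

$$\frac{\partial_\alpha\theta_*}{s_\alpha^2}=-\frac{c_\beta-c_\alpha c_\psi}{2s_\alpha^4s_\beta}=-\frac{\partial_\beta j_*}{s_\beta^2}.$$

Since $F'=\frac2\pi\sin^2$, this says that $\partial_t\theta_*+\partial_yj_*=0$. The equation holds trivially in the other regions. Both functions are locally Lipschitz in the open square, so it holds weakly throughout.

The flux $j_*$ vanishes near $y=0$ and $y=1$, except at the times $\kappa$ and $1-\kappa$ respectively. Also, $h_*$ is continuous. It follows that $\partial_th_*=j_*\ge0$, and that $h_*(0,\cdot)$ is constant.

As $t\to0$ the density tends to $\mathbf 1(y<\kappa)$, and as $t\to1$ it tends to $\mathbf 1(y>1-\kappa)$. Hence $h_*\in\mathcal H(g)$.

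*Optimality.* The function

$$\phi=\frac2\pi\,(\alpha c_\psi-s_\alpha c_\beta)$$

satisfies $\partial_y\phi=\epsilon$ and $\partial_t\phi=u/\epsilon$. The functions $1/\epsilon$, $\partial_t\phi$ and $\partial_t\partial_y\phi$ are integrable on the square, since $s_\alpha\asymp\min\{t,1-t\}^{1/3}$, and similarly for $s_\beta$.

Let $h\in\mathcal H(g)$, and put $f=h-h_*$. Then $f$ vanishes on the boundary. The singular part of the time derivative of $h$ is non-negative. Integrating by parts, first in $t$ and then in $y$, gives

$$\iint\epsilon\,(j_h-j_*)\le-\iint f\,\partial_t\partial_y\phi=\iint\partial_yf\,\partial_t\phi=-\iint\frac u\epsilon\,(\theta_h-\theta_*).$$

Now $\tau(\theta,j)\le\theta(1-\theta)/\epsilon+\epsilon j$, with equality at $(\theta_*,j_*)$. Writing $q(\theta)=(1-u)\theta-\theta^2$, we obtain

$$\mathcal I(h)-\mathcal I(h_*)\le\iint\frac{q(\theta_h)-q(\theta_*)}\epsilon\le-\iint\frac{(\theta_h-\theta_*)^2}\epsilon .$$

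The last step holds because $\theta_*$ maximises $q$ on $[0,1]$. So $h_*$ is the unique maximiser, up to null sets.

Theorem 3.1 and the Borel–Cantelli lemma give almost sure convergence in $L^1$. Monotonicity, the boundary conditions and the continuity of $h_*$ upgrade this to uniform convergence. ∎

**Remark 4.2.** The optimal value is

$$\mathcal I(h_*)=\frac2{\pi^2}\iint D_+\,\frac{s_\beta}{s_\alpha}\,d\alpha\,d\beta=\frac2{\pi^2}\int_0^\pi\frac43\,s_\alpha^2s_\psi^3\,d\alpha=\frac{4\sin^3\psi}{3\pi}.$$

This is the first moment of the upper $\kappa$-fraction of the semicircle law on $[-2,2]$. It agrees with the random matrix identity recalled in the introduction, which we have not used.

The boundary $D=0$ of the frozen regions is an ellipse in the coordinates $(\cos\alpha,\cos\beta)$. Also, $\theta_*$ is the probability that the product of independent uniform elements of two conjugacy classes of $SU(2)$, with angles $\alpha$ and $\beta$, has angle at most $\psi$.

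### 4.2 Random points in a diamond

Take $n$ independent uniform points in $\{|x|+|y|\le1\}$. Let $\lambda$ be the Robinson–Schensted shape of the permutation they define. Put

$$\Phi(r)=\sqrt2\,r-r^2/2\quad(0\le r\le\sqrt2),\qquad \Phi(r)=1\quad(r>\sqrt2).$$

The following was conjectured in [22].

**Theorem 4.3.** *For every $r\ge0$,*

$$\frac1n\sum_{i\le r\sqrt n}\lambda_i\longrightarrow\Phi(r)\quad\text{in probability.}$$

*Thus the diagram of $\lambda$, scaled by $\sqrt n$, converges to the right isosceles triangle with legs $\sqrt2$.*

We use standard facts about tableaux, for which see [11, 21]. We identify a tableau with its reading word, and write $\equiv$ for Knuth equivalence. Let $G_k(w)$ be the largest size of a union of $k$ increasing subsequences of a word $w$. By Greene's theorem it is the sum of the first $k$ rows of the shape of $w$, so it is invariant under $\equiv$.

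We also need the following property. For words $w,v$ and a letter $x$, with all letters distinct,

$$G_k(xw)=G_k(w)\quad\Longrightarrow\quad G_k(xwv)=G_k(wv). \tag{5}$$

Indeed, deleting the first letter of a word acts on its recording tableau by a jeu de taquin slide from the top left corner, and removes from the shape the box where the slide ends. The recording tableau of $xwv$ extends that of $xw$, so its slide continues the slide for $xw$. Slides move only right and down. If the latter ends below row $k$, then so does the former.

In the next lemma, a rectangular tableau plays the role of the interlacing array of Section 2.

**Lemma 4.4.** *Take a Poisson process of unit intensity in $\{0\le y\le t,\ y\le x\le y+\ell\}$. Let $v$ be the word of its $x$-coordinates, in order of increasing $y$. For all positive integers $k$ and $s$,*

$$\mathbb EG_k(v)\le ks+\ell t\Big(\frac k{k+s}+\frac{ks}{\ell^2}\Big).$$

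*Proof.* We construct a tableau $P(y)$ with $k$ rows, $s$ columns and distinct real entries in $[y,y+\ell]$. Initially its entries are independent uniform points, arranged according to a uniform standard tableau, independently of the Poisson process. It changes in two ways.

*Promotion.* When $y$ reaches the smallest entry, delete that entry by jeu de taquin and put $y+\ell$ in the vacated corner. Promotion is a bijection of standard tableaux, so these moves preserve the uniform law in the moving window.

*Insertion.* At a Poisson point $(x,y)$, replace $P$ by the tableau $P'$, of the same shape, determined by $Px\equiv x'P'$ for a letter $x'$. For a given set of $ks+1$ values, row insertion puts the pairs $(P,x)$ in bijection with the tableaux of shapes $(s+1,s^{k-1})$ and $(s^k,1)$. Column insertion does the same for the pairs $(x',P')$. So $P'$ is well defined and is again uniform.

Call an insertion *good* if it produces the shape $(s+1,s^{k-1})$. By the hook length formula, this has probability

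$$\prod_{i=k}^{k+s-1}\frac i{i+1}=\frac k{k+s}.$$

Thus the mean number of good insertions is $\ell tk/(k+s)$. The mean number of promotions is $kst/\ell$.

Let $v_y$ be the word of the Poisson points above height $y$. We follow the quantity $G_k(P(y)v_y)$.

At a promotion it drops by at most one. Indeed, deleting the smallest letter of the old tableau and deleting the largest letter of the new one give equivalent words.

At an insertion it changes from $G_k(x'P'v_y)$ to $G_k(P'v_y)$, which is again a drop of at most one. If the insertion is not good, then $G_k(x'P')=ks=G_k(P')$, and by (5) there is no drop.

The quantity starts at no less than $G_k(v)$ and ends at $ks$. Taking expectations proves the lemma. ∎

*Proof of Theorem 4.3.* Adding a point changes $G_k$ by at most one. We may therefore use a Poisson process of unit intensity in a diamond of area $n$.

In coordinates along and across the diagonal $x=y$, the diamond is the square $[0,\sqrt n]^2$. Increasing subsequences are then the sets of points covered by graphs of $1$-Lipschitz functions from $[0,\sqrt n]$ to itself.

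Fix $0<r<\sqrt2$ and put $k=\lfloor r\sqrt n\rfloor$. Divide $[0,\sqrt n]$ into $1/\delta$ equal cells. The *type* of a family of $k$ such functions records how many start in each cell and how many end in each cell. The number of types is polynomial in $n$.

Let $Y_\sigma$ be the largest number of points covered by a family of type $\sigma$. Adding a point changes it by at most one. So a deviation from its mean of order $n$ has probability exponentially small in $n$. Hence

$$G_k\le\max_\sigma\mathbb EY_\sigma+o(n)\quad\text{in probability.}$$

Reflecting the square interchanges starts and ends, and preserves the law of the points. So $\sigma$ and its reversal have the same mean.

Place copies of the square along the diagonal strip of horizontal width $\ell=\sqrt{2n}$, with gaps of length $\delta\sqrt n$. In these copies use optimal families of type $\sigma$ and of the reversed type, alternately. Their ends can be matched cell by cell and joined across the gaps by $1$-Lipschitz segments. Lemma 4.4, with $s=\lceil\ell-k\rceil$ and $t\to\infty$, gives

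$$\mathbb EY_\sigma\le(1+\delta)\,n\Big(\frac k{k+s}+\frac{ks}{\ell^2}\Big)=(1+\delta)\,n\,\big(\Phi(r)+o(1)\big).$$

Letting $\delta\to0$, we conclude that

$$\sum_{i\le r\sqrt n}\lambda_i\le n\Phi(r)+o(n)\quad\text{in probability.}$$

The bound is trivial for $r\ge\sqrt2$. By monotonicity it holds uniformly in $r$. By the symmetry $x\mapsto-x$, it also holds for the conjugate partition $\lambda'$. Therefore, for $r\le\sqrt2$,

$$\sum_{i>k}\lambda_i=\max_{l\ge0}\Big(\sum_{i\le l}\lambda_i'-kl\Big)\le n\max_{r'\ge0}\big(\Phi(r')-rr'\big)+o(n)=n\,(1-\Phi(r))+o(n).$$

This is the matching lower bound. The case $r>\sqrt2$ follows by monotonicity. ∎

## Appendix

**Lemma A.1.** *Consider a rectangle with $n$ lines and duration $T$, and let $\epsilon>0$. There is a random variable $\Xi\ge0$, with $\mathbb E\,\Xi\le Cn(T/\epsilon+\epsilon)$ for an absolute constant $C$, such that every height function on the rectangle satisfies*

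$$\mathcal W(H)\le\Xi+\epsilon\sum_{m_0\le m\le m_1}\big(H(m,t_1)-H(m,t_0)\big).$$

*Proof.* On each line, let $\tilde B_m$ be the step function that starts at $B_m(t_0)$ and is reset to $B_m$ whenever the two differ by $\epsilon/2$. Let $\nu_m$ be its number of jumps. By scaling and the renewal theorem, $\mathbb E\nu_m\le C(T/\epsilon^2+1)$.

Since $|B_m-\tilde B_m|\le\epsilon/2$, summation by parts gives

$$\int\eta_m\,dB_m\le\frac\epsilon2\big(\nu_m+1+\operatorname{TV}(\eta_m)\big).$$

The total variation of $\eta_m$ is at most the sum of the increases of $H(m-1,\cdot)$ and $H(m,\cdot)$. Now sum over $m$. ∎

**Lemma A.2.** *Let $P(m,t)=jt-\theta m+\mathrm{const}$, and suppose that $c=\min\{\theta,1-\theta,j\}>0$. Let $D_1,\dots,D_r$ be subsets of a rectangle. On each $D_i$, suppose we are given the restriction of a height function that is within $b_i$ of $P$ there. If*

$$\operatorname{dist}_\infty(D_i,D_{i'})\ge(b_i+b_{i'})/c\qquad(i\ne i'),$$

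*then these data extend to a height function on the rectangle.*

*Proof.* Let $H$ denote the given function on $D=\bigcup D_i$. We claim that

$$H(m,t)\ge H(m',t')-(m-m')_+\qquad\text{for points of $D$ with }t\ge t'. \tag{6}$$

Within one $D_i$ this holds because $H$ comes from a height function. For points in different sets, it follows from the separation assumption and the inequality

$$P(m,t)-P(m',t')+(m-m')_+\ge c\max\{|m-m'|,\ t-t'\}.$$

Now choose a sufficiently negative integer $A_0$, and set

$$\hat H(m,t)=\max\Big\{A_0,\ \sup_{(m',t')\in D,\ t'\le t}\big(H(m',t')-(m-m')_+\big)\Big\}.$$

This is a height function, and by (6) it agrees with $H$ on $D$. ∎

## References

[1] T. Assiotis, N. O'Connell, J. Warren, Interlacing diffusions, *Séminaire de Probabilités L*, Lecture Notes in Math. 2252 (2019).

[2] G. Barraquand, P. Le Doussal, A stationary model of non-intersecting directed polymers, *J. Phys. A* 56 (2023).

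[3] R. Basu, S. Ganguly, A. Hammond, M. Hegde, Interlacing and scaling exponents for the geodesic watermelon in last passage percolation, *Comm. Math. Phys.* 393 (2022).

[4] A. Berenstein, D. Kazhdan, Geometric and unipotent crystals II, *Contemp. Math.* 433 (2007).

[5] É. Brunet, B. Derrida, Probability distribution of the free energy of a directed polymer in a random medium, *Phys. Rev. E* 61 (2000).

[6] Y. Chabrillac, J.-P. Crouzeix, Continuity and differentiability properties of monotone real functions of several real variables, *Math. Programming Stud.* 30 (1987).

[7] R. Chhaibi, *Littelmann path model for geometric crystals, Whittaker functions on Lie groups and Brownian motion*, PhD thesis, Paris VI (2013).

[8] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, *J. Amer. Math. Soc.* 14 (2001).

[9] T. Emig, M. Kardar, Probability distributions of line lattices in random media from the 1D Bose gas, *Nuclear Phys. B* 604 (2001).

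[10] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley (1986).

[11] W. Fulton, *Young Tableaux*, Cambridge University Press (1997).

[12] S. G. G. Johnston, N. O'Connell, Scaling limits for non-intersecting polymers and Whittaker measures, *J. Stat. Phys.* 179 (2020).

[13] A. Kuniba, H. Lyu, M. Okado, Randomized box–ball systems, limit shape of rigged configurations and thermodynamic Bethe ansatz, *Nuclear Phys. B* 937 (2018).

[14] T. Lam, P. Pylyavskyy, R. Sakamoto, Rigged configurations and cylindric loop Schur functions, *Ann. Inst. Henri Poincaré D* 5 (2018).

[15] B. R. Marsh, K. Rietsch, The B-model connection and mirror symmetry for Grassmannians, *Adv. Math.* 366 (2020).

[16] A. P. Metcalfe, N. O'Connell, J. Warren, Interlaced processes on the circle, *Ann. Inst. Henri Poincaré Probab. Stat.* 45 (2009).

[17] N. O'Connell, A path-transformation for random walks and the Robinson–Schensted correspondence, *Trans. Amer. Math. Soc.* 355 (2003).

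[18] N. O'Connell, Directed polymers and the quantum Toda lattice, *Ann. Probab.* 40 (2012).

[19] N. O'Connell, M. Yor, Brownian analogues of Burke's theorem, *Stochastic Process. Appl.* 96 (2001).

[20] K. Rietsch, L. Williams, Newton–Okounkov bodies, cluster duality, and mirror symmetry for Grassmannians, *Duke Math. J.* 168 (2019).

[21] B. Sagan, *The Symmetric Group*, 2nd ed., Springer (2001).

[22] J. Sjöstrand, Monotone subsequences in locally uniform random permutations, *Ann. Probab.* 51 (2023).

[23] J. Warren, Dyson's Brownian motions, intertwining and interlacing, *Electron. J. Probab.* 12 (2007).
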